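\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}
\newtheorem{case}{Case}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The number of triangulations of the 3-sphere]{An exponential bound on the number of triangulations of the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the 3-sphere has at most $C^n$ triangulations with $n$ tetrahedra. This answers a question of Ambj\o rn, Durhuus and Jonsson, and of Gromov. The same bound holds for all Seifert fiber spaces with first homology of odd order, counted together.
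\end{abstract}
\maketitle

\section{Introduction}

Much is known about how to tell whether a triangulation represents a simple 3-manifold. Rubinstein and Thompson \cite{R,Th} solved this problem for the 3-sphere. Li \cite{Li} completed the solution for Seifert fiber spaces by finding immersed vertical tori in the small ones. Short certificates are now known in several cases \cite{Sc,LS,BS}. In this paper we ask how large the set being recognized is. The number of triangulated 3-manifolds with $n$ tetrahedra grows like $n^{cn}$ (see \cite{CP}), while the number of triangulations of the 2-sphere is only exponential \cite{T}. Ambj\o rn, Durhuus and Jonsson \cite{ADJ} needed an exponential bound for the 3-sphere in simplicial quantum gravity, and Gromov \cite{G} asked whether one holds. We show that it does.

\begin{thm}\label{T1}
There is a constant $C$ such that $S^3$ has at most $C^n$ triangulations with $n$ tetrahedra, up to isomorphism.
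\end{thm}

Here a triangulation is any face pairing of tetrahedra that gives the manifold. A simplicial 3-sphere with $v$ vertices has $O(v^2)$ tetrahedra. So Theorem~\ref{T1} and the lower bound in \cite{NSW} show that there are $2^{\Theta(v^2)}$ such spheres.

Let $\Y$ be the class of closed connected 3-manifolds $Y$ with $H_1(Y;\Z_2)=0$ and zero simplicial volume. It contains every Seifert fiber space with first homology of odd order. We prove the following stronger statement.

\begin{thm}\label{T2}
There is a constant $C$ such that the manifolds in $\Y$ have, altogether, at most $C^n$ triangulations with $n$ tetrahedra.
\end{thm}

We give the manifold a metric of bounded geometry and volume $O(n)$. We then shrink it to nothing by Ricci flow, in such a way that a net in it changes by only $O(n)$ local moves. Read backwards, these moves describe the triangulation in $O(n)$ bits. Three things have to be arranged. First, the geometry must stay bounded for a time that depends on $n$. We achieve this by filling collapsing circle fibers with orbifold solid tori, which the flow then enlarges. Second, undoing a cut must not require naming a distant point. The cuts either separate or are recorded on a planar surface, which plays the role of the base of a Seifert fibration. Third, nearly hyperbolic regions must not drift. We slow the flow down there, at a rate that keeps a suitable integral of the scalar curvature decreasing.

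Exponential bounds were known for locally constructible spheres \cite{DJ}. These include the shellable spheres but not all spheres \cite{BZ}. See \cite{AB} for other special classes. To our knowledge, the earlier bounds for all 3-spheres were of factorial type. Our main tool is Perelman's work \cite{P1,P2}, in the form given by Bamler \cite{Ba}. The counting argument in Section~\ref{S2} is due to Sleator, Tarjan and Thurston \cite{STT}. We also borrow surgery before the singular time from \cite{B+}, integrals of scalar curvature from Anderson \cite{An}, a conformal deformation from Lohkamp \cite{Lo}, collars from Mantoulidis and Schoen \cite{MS}, and Ricci flow with a variable speed from Yang \cite{Y}. The filling of a short fiber resembles Witten's construction in \cite{W}, and entropy through surgeries was studied by Zhang \cite{Z}.

\section{Local moves}\label{S2}

\begin{notation}
The letters $C$ and $c$ denote positive constants. A quantity is \emph{bounded} if it has a bound that depends neither on $n$ nor on the stage of the construction. We write $R$ for scalar curvature and $Q=|\Rm|$.
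\end{notation}

\begin{definition}
A \emph{local move} on a graph attaches a new vertex to an old one by an edge, or adds an edge between two vertices at distance two, or deletes an edge or a vertex. All graphs, including the intermediate ones in a sequence of moves, have bounded degree.
\end{definition}

\begin{lemma}[cf.\ \cite{STT}]\label{count}
At most $C^t$ graphs can be obtained from planar graphs with at most $t$ vertices by at most $t$ local moves.
\end{lemma}
\begin{proof}
There are exponentially many planar graphs \cite{T}. Fix one, and number the vertices in order of appearance. Each move involves a bounded connected set of vertices, and moves with disjoint sets commute. Call a move \emph{ready} if all earlier moves sharing a vertex with it have been performed.

Put all vertices on a stack. If a ready move involves the top vertex, write down which move it is, perform it, and push the vertices involved. There are boundedly many possibilities for this move. Otherwise write a blank and pop the stack. A move becomes ready only at the start, or when a move sharing a vertex with it is performed. Hence all moves have been performed when the stack is empty. We have written $O(t)$ symbols, and they determine the result.
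\end{proof}

\begin{lemma}\label{lip}
Suppose that $G$ and $G'$ agree outside sets of at most $a$ vertices. Suppose there is a map from the vertices of $G$ to those of $G'$ that is the identity on the common part, has bounded fibers, and takes adjacent vertices to vertices at bounded distance. Then $G$ is obtained from $G'$ by $O(a)$ local moves.
\end{lemma}
\begin{proof}
Attach each missing vertex of $G$ to its image. Add each missing edge by sliding one of its ends along a path of bounded length. Then delete what is not in $G$.
\end{proof}

\section{Orbifolds and their nets}\label{S3}

We fix a large prime $k$, to be specified in Lemma~\ref{refill}. An \emph{orbifold} is closed and oriented, possibly disconnected, and its singular set is a link with isotropy $\Z_k$. We call the components of this link \emph{marked curves}. A \emph{teardrop} is an embedded sphere that meets the link transversely once, and a \emph{football} is one that meets it twice. A compact suborbifold without teardrops is finitely covered by a manifold \cite[Corollary 1.3]{BLP}, and we call it \emph{good}. For the basic Riemannian geometry and Ricci flow of orbifolds, see \cite{KL2}. A metric has \emph{$\Lambda$-bounded geometry} if $|\nabla^j\Rm|\le\Lambda$ for $j\le10$ and unit balls have volume at least $1/\Lambda$.

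\begin{definition}
An orbifold is \emph{admissible} if each component $N$ of the exterior of its marked curves embeds in some $Y\in\Y$. We use the following \emph{operations}.
\begin{enumerate}
\item[(a)] Cut along a football, or a sphere missing the marked curves, and cap both sides.
\item[(b)] Replace a solid torus, unmarked or with marked core, or an unmarked $T^2\times I$, by solid tori with marked cores.
\item[(c)] Delete a component.
\item[(d)] Unmark a curve that meets a teardrop, cut along this sphere, and cap both sides.
\item[(e)] Replace a tube about a marked curve by an unmarked solid torus whose meridian bounds a disk in $Y-\operatorname{int}N$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{top}
The operations preserve admissibility. The spheres in (a) and the tori in (b) separate. A football that meets one marked curve twice separates, and the cut splits this curve in two. A cut along any other football does not separate, and joins two marked curves.
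\end{lemma}
\begin{proof}
Every closed surface in $Y$ is two-sided and separating, and connected summands of $Y$ lie in $\Y$. Each operation replaces $N$ by a submanifold of $Y$ with its boundary spheres capped. Such a manifold embeds in summands of $Y$. A football meeting one curve twice gives an annulus in $N$. Together with an annulus in $\partial N$, it forms a closed surface, which separates.
\end{proof}

\begin{definition}
A \emph{reduction} of $(O,g)$ is a finite sequence of operations and deformations of the metric that ends with the empty set. We require that all metrics be uniformly bi-Lipschitz to metrics of bounded geometry. Each operation may change only sets of bounded diameter, together with a tube about the curve in (d) and (e). The old and new tubes must have meridian disks of bounded diameter. The \emph{cost} is the number of operations, plus the lengths of the curves in (d) and (e), plus
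\[
\iint \sup_{B(x,1)}|\partial_tg|\,dx\,dt .
\]
\end{definition}

Fix $\eps$ much smaller than the scale of the geometry. A \emph{net} is a graph whose vertices are $\eps/4$-separated and $\eps$-dense. Vertices at distance less than $5\eps$ are joined, and vertices at distance more than $20\eps$ are not.

\begin{lemma}\label{net}
Suppose that $M\in\Y$ has a metric of volume at most $t$ with a reduction of cost at most $t$. Then a net in $M$ is obtained from a planar graph with $O(t)$ vertices by $O(t)$ local moves.
\end{lemma}
\begin{proof}
During a deformation we change the net only when forced. We insert a vertex at a point at distance at least $\eps$ from all others, remove a vertex that comes within $\eps/4$ of another, and add or delete edges at the two thresholds. Before a removal, and between two changes of the same edge, nearby lengths must change by a definite factor. So there are $O(t)$ such events. Since the net is empty at the end, there are also $O(t)$ insertions.

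We keep a second graph $F$, initially empty, made of one-skeleta of planar surfaces joined by trees. Each marked curve is identified with a boundary circle of one of these surfaces. The vertices of this circle are spaced at distances comparable to $\eps$, and are linked to nearby vertices of the net. Some other vertices of $F$ are joined to the net by single edges, called \emph{loose links}. Consider the graph with a node for each component of $O$ and of $F$, and an edge for each marked curve and each loose link. We keep this graph a tree, as follows.

When part of a marked curve changes, we attach a strip to its surface along that part. When a vertex of the net is removed, we move its links to a neighbor. Two loose links at the same vertex of the net are joined at a new vertex of $F$, which receives a single loose link. A new marked curve gets a new disk. When a marked curve disappears, we keep one of its links as a loose link. A deleted component becomes a vertex of $F$. After a cut along a separating sphere or torus, we add a vertex to $F$ with a loose link to each side.

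After a cut along a football, we attach a band to the surfaces at its two marked points. If these lie on different curves, the surfaces lie in different components of $F$, so the result is planar. Otherwise, by Lemma~\ref{top}, the band splits a boundary circle and the cut splits a component of $O$. Again the surface is planar and we still have a tree.

In each case the union of the net and $F$ before the change is recovered from the union after it by Lemma~\ref{lip}. The links of a vanished curve are restored one after another along that curve. In (d) we first restore an edge between the two caps, by sliding one of its ends around the formerly marked curve. The number of moves is proportional to the cost. At the end only $F$ remains. It is planar and has $O(t)$ vertices.
\end{proof}

\section{Scalar curvature}\label{S4}

Let $\kappa>0$ be a small constant, chosen later. All our metrics will satisfy $R\ge-7\kappa$. Put $E=\Ric+2\kappa g$ and $u=R+6\kappa$, and define
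\[
\Psi(g)=\int e^{-u/4\kappa}\,d\!\vol .
\]
The normalized Ricci flow $\partial_tg=-2E$ differs from Ricci flow only by rescaling. It satisfies $\partial_tu=\Delta u+2|E|^2-4\kappa u$ and $\partial_t\,d\!\vol=-u\,d\!\vol$. So it preserves $R\ge-7\kappa$, and
\begin{equation}\label{diss}
\frac{d\Psi}{dt}=-\int e^{-u/4\kappa}\Big(\frac{|\nabla u|^2}{16\kappa^2}+\frac{|E|^2}{2\kappa}\Big)d\!\vol .
\end{equation}
When $\kappa$ is small, a definite increase of $R$ outweighs any bounded increase of volume. We use this repeatedly.

\begin{lemma}\label{spread}
Let $U$ be a connected smooth domain with $R\ge-1$, and let $U_0,U_1\subset U$ be a ball and a compact set. There is a function $0\le\psi\le C$, supported in $\overline U$, with $\psi\ge c$ on $U_1$ and the following property. For small $\eps$, the metric $(1-\eps\psi)^4g$ has scalar curvature at least $R+\eps\psi$ outside $U_0$, and at least $R-C\eps$ on $U_0$. The constants depend only on the bi-Lipschitz type of $(U,U_0,U_1)$.
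\end{lemma}
\begin{proof}
Solve $(1-\Delta)G=f$ with $G=0$ on $\partial U$, where $f$ is a bump function in $U_0$. The Harnack inequality bounds $G$ above, and below on $U_1$. Let $\psi=\theta(G)$, where $\theta$ is convex, increasing, and vanishes to infinite order at $0$. Then $\Delta\psi\ge\psi$ outside $U_0$, and $\Delta\psi\ge-C$ everywhere. The new scalar curvature is $(1-\eps\psi)^{-5}\big(R(1-\eps\psi)+8\eps\Delta\psi\big)$.
\end{proof}

We say that we \emph{spread} curvature from $U_0$ over $U_1$. Functions $\psi$ with bounded overlap can be added. We also use the following gluing theorem \cite{BH}. Suppose two metrics induce the same metric on a common boundary, and the outward mean curvatures have nonnegative sum. Then the union can be smoothed in an arbitrarily thin layer, with arbitrarily small $C^0$ change and arbitrarily small loss of scalar curvature.

\begin{lemma}\label{fill}
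Let $g_0=dr^2+\gamma_r$ be a flat $T^2$-invariant metric on $T^2\times[0,1]$. Let $H$ be the mean curvature of $T^2\times\{0\}$ with respect to $\partial_r$. Let $\alpha$ be a slope of length $l$ on this torus, let $j\in\{1,k\}$, and suppose $2\pi/(jl)>H$.

Suppose that a collar in an orbifold, rescaled by $\lambda^{-2}$, is sufficiently $C^2$-close to $g_0$, and that $\kappa\lambda^2$ is small. Then we can replace what lies beyond $T^2\times\{0\}$ by a solid torus with meridian $\alpha$ and core of order $j$, so that:
\begin{enumerate}
\item $R\ge c\lambda^{-2}$ on the solid torus and on the inner half of the collar;
\item on the outer half the metric shrinks conformally, $R$ does not decrease, and nothing changes near $T^2\times\{1\}$;
\item $\Psi$ drops by at least half of the contribution of the inner half of the collar.
\end{enumerate}
The constants do not depend on the size of $T^2$ transverse to $\alpha$.
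\end{lemma}
\begin{proof}
Take $\lambda=1$. Let $D$ be a disk of circumference $jl$ and small positive curvature. A quotient of $(D/\Z_j)\times\R$ is a solid torus with boundary $T^2\times\{0\}$ and meridian $\alpha$. Its boundary has mean curvature close to $2\pi/(jl)$. Glue it to $g_0$ and smooth the corner $T^2$-invariantly. Interpolate from $g_0$ to the given metric in the inner half of the collar. The losses of scalar curvature can be made as small as we like. So we obtain (1) and (2) by spreading curvature from balls along the core. The old scalar curvature on the collar is much less than $c$, and (3) follows.
\end{proof}

Perelman's estimates are not available in the presence of teardrops, so we must remove the small ones.

\begin{definition}
A metric is \emph{$\Lambda$-regular} if there is a smooth function $s:O\to(0,1]$ with $R+1\ge\Lambda^{-1}s^{-2}$ such that, on each ball $B(x,s(x))$ rescaled to unit size, the geometry is $\Lambda$-bounded and the first ten derivatives of $\log s$ are at most $\Lambda$. The \emph{Sobolev constant} is the least $S$ with
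\[
\|\phi\|_6^2\le S\int 4|\nabla\phi|^2+(R+1)\phi^2\quad\text{for all }\phi.
\]
\end{definition}

Summing the local Sobolev inequalities over a covering of bounded multiplicity bounds $S$ in terms of $\Lambda$. Let $\eps_1$ be the constant in Simon's theorem \cite{Si}. Thus a metric that is $(1+\eps_1)$-bi-Lipschitz to one of bounded geometry has a Ricci flow for a definite time. This flow stays uniformly bi-Lipschitz in the DeTurck gauge, and has bounded geometry at positive times.

\begin{lemma}\label{tear}
Let $(O,g)$ be $\Lambda$-regular with $s\ge s_1$, and let $\varrho>0$. If $\kappa$ is small enough, then operations (d) produce $(O',g')$ such that:
\begin{enumerate}
\item no ball of radius $\varrho$ contains a teardrop;
\item $\Psi(g')\le\Psi(g)$ and $R\ge-7\kappa$;
\item $g'$ is $(1+\eps_1)$-bi-Lipschitz to a metric whose geometry is bounded in terms of $\Lambda$ and $s_1$, independently of $\varrho$;
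\item the Sobolev constant of $g'$ is bounded in terms of $\Lambda$ alone.
\end{enumerate}
The changes occur within bounded distance of the curves that are unmarked. The metric $g'$ is uniformly smooth away from the cut spheres.
\end{lemma}
\begin{proof}
\emph{Smoothing the curves.} Let $\rho$ be small, depending on $\Lambda$. In Fermi coordinates about a marked curve, at scale $\rho s$, the metric is close to the product of a line and a flat cone of angle $2\pi/k$. Replace the unit disk of the cone by a smooth rotationally symmetric disk with positive curvature in its interior. Cut off the error between radii $1$ and $2$, and spread curvature from the core over the tube of radius $3$. If the spreading parameter tends to zero slowly with $\rho$, then $R$ rises by a definite amount on this tube, so $\Psi$ decreases. The new tube still converges to the product of a line and the smoothed cone. Let $g^*$ be the metric obtained by smoothing all marked curves.

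Let $A$ be large, and let $\Sigma$ be a closed connected two-sided stable minimal surface for $g^*$ of area at most $A$. We claim that $\Sigma$ meets the supports of the smoothings only in nearly horizontal disks. Otherwise, as $\rho\to0$, curvature estimates give a complete embedded stable surface in the product that is not horizontal. The product has $\Ric\ge0$. So this surface is totally geodesic and its normal has zero Ricci curvature \cite{SY}. It must then be vertical, over a complete geodesic that avoids the curved disk. Such a geodesic crosses itself, since $2\pi/k<\pi$. This proves the claim.

Stability gives $2\pi\chi(\Sigma)\ge\frac12\int_\Sigma R$. Each horizontal disk contributes nearly $2\pi(1-1/k)$ to the right side, and the rest contributes at least $-4\kappa A$. So there are at most two disks, and if there is one then $\Sigma$ is a sphere.

\emph{Choosing the spheres.} Minimize $g^*$-area among integral cycles with odd intersection number with the marked link. If the minimum is at most $A$, some component $\Sigma$ of the minimizer has odd intersection number. By the above, $\Sigma$ is a sphere that crosses one marked tube once and misses the others. Unmark that curve and cut along $\Sigma$. Repeat in the cut manifold, using the earlier spheres as barriers, until the minimum exceeds $A$.

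The spheres have bounded diameter. They are also a definite distance apart. Indeed, two very close ones would be parallel by the Harnack inequality, whereas the later one crosses a tube that the earlier one misses. Now restore $g$ along the curves that are still marked. This does not affect the spheres.

\emph{The caps.} Let $\gamma$ and $K$ be the metric and curvature of a sphere $\Sigma$, and let $m=\min_\Sigma R$. The metric $\gamma+\phi^2dz^2$ has scalar curvature $2K-2\Delta\phi/\phi$. If $\phi$ is the first eigenfunction $\phi_1$ of the stability operator, this is at least $R$ pointwise. If $\phi$ is the first eigenfunction $\phi_2$ of $-\Delta+K$, it is a constant that exceeds $m$ by a definite amount, because $R$ is large where $\Sigma$ crosses a tube. Normalize so that $\max\phi_2/\phi_1=1$, and put $\phi=\phi_1+\phi_2$. The resulting cylinder has $R\ge m+c_1$, with $c_1>0$ depending on $A$. By curvature and gradient estimates at scale $\rho s$, it is regular with a constant depending only on $\Lambda$.

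We join $(\gamma,\phi)$ to a round cylinder by a path of warped products with $R\ge m+c_1/2$. First run Ricci flow on $\Sigma\times S^1$, with the circle very long. This preserves the warped form and the lower bound on $R$. For unit time it also preserves a Sobolev inequality \cite{Ye}, so the flow is uniformly noncollapsed. By \cite[12.1]{P1} there is $K_0$, depending only on $\Lambda$, such that points with $Q\ge K_0/t$ are modeled on ancient solutions of nonnegative curvature. In such a limit $\phi$ is positive and concave, hence constant, and the limit is a round cylinder. So either $\Sigma$ becomes nearly round, and we stop, or at time $1$ the geometry is bounded in terms of $\Lambda$.

In the second case, change $\phi$ linearly to the first eigenfunction of $-\Delta+K$. Then run Ricci flow on $\Sigma$, keeping $\phi$ equal to this eigenfunction. The eigenvalue does not decrease \cite{Ca}. The isoperimetric profile starts above that of a Rosenau solution of the same area and of a small fixed width, and it stays above \cite{AnB}. So the geometry stays bounded, independently of $A$, until the area is bounded too. After a further bounded normalized time, $\Sigma$ is nearly round.

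Now form a collar $\gamma_{z/T}+\phi_{z/T}^2dz^2$ along this path, constant for a distance $10\varrho$ at the start. Close it with a smoothed hemisphere. For large $T$, this is a cap of bounded size with $R\ge m+c_1/3$. Attach a copy to each side of $\Sigma$. Both mean curvatures vanish, so we can smooth the corners.

Finally, spread curvature from a ball in each cap over a neighborhood of $\Sigma$. We choose the parameter so that $R\ge m+c_1/4$ on the cap, and the corner smoothing so that its loss is made good. A cap contributes at most $Ce^{-(m+c_1/4)/4\kappa}$ to $\Psi$. Near the minimum point of $R$ on $\Sigma$ there is a ball of definite size where $R\le m+c_1/8$, and there we have raised $R$ by a definite amount. This gains at least $ce^{-(m+c_1/8)/4\kappa}$. These balls have bounded overlap, so (2) holds for small $\kappa$.

Before the corners are smoothed, the metric is uniformly Lipschitz across them at the local scale. This gives (3). It also gives (4), by a partition of unity subordinate to the old part and long pieces of the collars.

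Suppose a ball of radius $\varrho$ contains a teardrop. By (3) it contains one whose area is bounded in terms of $\varrho$, $\Lambda$ and $s_1$. This teardrop can enter only the constant parts of the collars. Projecting it out of them gives a cycle of comparable area with odd intersection number. This is impossible if $A$ was chosen large enough.
\end{proof}

\section{Ricci flow with surgery}\label{S5}

A \emph{$\delta$-neck of scale $\lambda$} is a region that, rescaled by $\lambda^{-2}$, is $\delta$-close in $C^{[1/\delta]}$ to the round cylinder $(S^2/\Z_j)\times(-1/\delta,1/\delta)$, where $j\in\{1,k\}$. Strong necks, caps, normalized initial conditions and precise cutoff are as in \cite[Section 2]{Ba}. Precise cutoff includes Hamilton--Ivey pinching, and it allows surgery at nonsingular times. We need the following facts.

\begin{theorem}[{\cite[Propositions 2.15, 2.16, Corollary 3.3]{Ba}}]\label{bam}
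Fix a small $\eps_0$. There are positive functions $\delta(t)$ and $r(t)$ such that every Ricci flow with surgery on a closed oriented 3-manifold, with normalized initial conditions and $\delta(t)$-precise cutoff, satisfies the following.
\begin{enumerate}
\item[(A)] A point with $Q\ge r(t)^{-2}$ has $|\nabla Q^{-1/2}|\le C$. Either it lies in a component of pinched positive curvature, or it is noncollapsed at scale $Q^{-1/2}$ and is the center of a strong $\eps_0$-neck or of a cap.
\item[(B)] Given $w,L,m$, there are positive $T,\bar\rho,K,\tau,c_2$ such that for $t>T$ the following holds. Let $\rho(x)$ be the largest $r$ with $\sec\ge-r^{-2}$ on $B(x,r)$. If $\vol B(x,\rho(x))\ge w\rho(x)^3$, then $\rho(x)>\bar\rho\sqrt t$. If $r\le\min(\rho(x),\bar\rho\sqrt t)$ and $\vol B(x,r)\ge wr^3$, then $|\nabla^j\Rm|\le Kr^{-2-j}$ on $B(x,Lr)$ for $j\le m$. If also the surgeries in $[t-r^2,t]$ are $c_2rt^{-1/2}$-precise, then this ball survives backwards for time $\tau r^2$ with the same bounds.
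\end{enumerate}
\end{theorem}

Pinching and (A) imply bounded curvature at bounded distance (\cite[4.2]{P2}, \cite[Lemma 70.2]{KL}). That is, $Q\le C(L)Q(x)$ on $B(x,LQ(x)^{-1/2})$ once $Q(x)\min(t,r(t)^2)$ is large in terms of $L$.

\begin{definition}
Let $\lambda=Q(x)^{-1/2}$. The point $x$ is \emph{$(\delta,L)$-enclosed} if, for some $L'\le L$, both $R\lambda^2$ and $Q\lambda^2$ lie in $[1/L,L]$ on $B(x,L'\lambda)$, and every point at distance $L'\lambda$ from $x$ is the center of a $\delta$-neck not containing $x$.
\end{definition}

\begin{lemma}\label{necks}
Consider a flow on a good orbifold whose lift to a finite manifold cover is as in Theorem~\ref{bam}. For each $\delta$ there are $\delta',L,\xi$ such that, whenever $Q(x)\min(t,r(t)^2)\ge\xi$:
\begin{enumerate}
\item $x$ is $(\delta,L)$-enclosed;
\item if $x$ is the center of a $\delta'$-neck, then its lifts are centers of strong $\delta$-necks;
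\item for some $L'\in[1,L]$, the function $\log Q$ varies by at most $\delta L'$ on the ball of radius $L'$ about $x$ in the metric $Qg$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale a sequence of counterexamples so that $Q(x)=1$. The covers subconverge to a complete space $\widetilde X$ of nonnegative curvature, on which $Q$ has a positive limit. The orbifolds subconverge to a quotient $X$.

Suppose that $X$ contains a line. Then $\widetilde X$ splits, and we argue as in \cite[4.3]{P2}. A line cannot enter and leave a cap through its neck, so all points are centers of strong $\eps_0$-necks. Hence the flows converge smoothly on a backward time interval. The earlier slices have two ends, so the argument repeats. The limit is ancient, and is the shrinking round cylinder.

The deck transformations that move the base point a bounded distance converge to rotations of $S^2$, since $X$ contains a line. So they form a finite group preserving a cross-section. Every nontrivial element has a fixed point, so the group is trivial or $\Z_k$. After averaging the convergence is equivariant, and $X=(S^2/\Z_j)\times\R$. This proves (2).

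If $X$ is compact, (1) and (3) are clear. Otherwise let $y\to\infty$ in $X$. Bounded curvature at bounded distance, applied at $y$, gives $d(x,y)^2Q(y)\to\infty$. By Toponogov's theorem, the rescaled limits at $y$ contain lines. A diagonal argument and the previous paragraphs show that distant points are centers of arbitrarily precise necks. This gives (1). It also shows that $\log Q$ grows sublinearly in the metric $Qg$, which gives (3).
\end{proof}

We now describe how we cut. Call a family of disjoint $\delta'$-necks of scale at most $h$ \emph{sufficient} if it meets the middle half of every $\delta'/10$-neck of scale at most $h/4$. Sufficient families exist by maximality. Remove the middle of each member and attach two standard caps, equivariantly if $j=k$ (\cite[4.4]{P2}, \cite[Section 72]{KL}). For small $\delta'$ this preserves pinching. We use a model cap whose scalar curvature exceeds that of the cylinder on its curved part. Near its edge the surgery is a conformal shrinking that increases $R$. Further in, $R$ exceeds its value on the removed part, and the volume is smaller. So $\Psi$ does not increase.

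Suppose that $x$ is $(\delta'/100,L)$-enclosed and $Q(x)\ge Dh^{-2}$, where $D=100L$. The neck about any point at distance $L'\lambda$ from $x$ contains a cutting sphere on each side of that point. So after the cut, the component of $x$ has diameter at most $CL\lambda$. We delete all components containing a point with $Q\ge2Dh^{-2}$, and only components containing a point with $Q\ge Dh^{-2}$. We call this procedure \emph{cutting at scale $h$}. If all points with $Q\ge Dh^{-2}$ are enclosed, the result has $Q\le CDh^{-2}$.

Fix $\delta'_0$ small enough for the surgery just described. Fix $\delta_0\le\delta_0'/100$ small enough for the estimate at the end of the next proof. From now on, a \emph{universal} constant is one that depends neither on $\kappa$ nor on the bound for the geometry of the initial metric.

\begin{lemma}\label{flow}
Given $\Lambda$ and $N$, there are $\varrho,\sigma>0$ with the following property. Suppose $g$ is $(1+\eps_1)$-bi-Lipschitz to a metric of $\Lambda$-bounded geometry, and no ball of radius $\varrho$ contains a teardrop. Then there is a Ricci flow with surgery on $[0,1]$ starting at $g$, with boundedly many surgery times and bounded geometry at times bounded away from $0$. Its surgeries are operations (a) and (c) on sets of bounded diameter. For $t\in[1/2,1]$:
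\begin{enumerate}
\item the curvature is pinched, and unit balls are good;
\item the estimates (B) hold with universal constants for $1/w,L,m\le N$, and the backward estimate holds for $r\ge\sigma$;
\item points with $Q\ge(N\sigma)^{-2}$ are $(\delta_0,L_0)$-enclosed and satisfy $|\nabla Q^{-1/2}|\le C$, with $L_0$ and $C$ universal;
\item if $r\in[\sigma,1]$ and $Q\le r^{-2}$ on $B(x,r)$, then $\vol B(x,r)\ge w_0r^3$, where $w_0$ depends only on the Sobolev constant of $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Flow for a short time to obtain bounded geometry, and restart the clock. To apply Theorem~\ref{bam}, scale the metric up so that its lifts are normalized and the times in (2) exceed $T$. Choose $\sigma$ so small that Lemma~\ref{necks} applies with $\delta_0$ wherever $Q\ge(N\sigma)^{-2}$. Choose a precision $\delta$ small enough for Theorem~\ref{bam} and for (2). Next choose $\delta'$ so that surgery on $\delta'$-necks is $\delta$-precise, using Lemma~\ref{necks}(2). Choose $L$ and $D$ for $\delta'/100$, and finally choose $h$ very small. We alternate cutting at scale $h$ with smooth flow for time $ch^2/D$.

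\begin{case}
$O$ is good.
\end{case}
We lift to a finite manifold cover and use induction. If the lifted flow has been precise so far, Lemma~\ref{necks} applies at the next cut. The removed pieces are covered by canonical neighborhoods, so they have the types required in \cite[Definition 2.11]{Ba}. Each cap is a distance nonincreasing image of the part that it replaces. So the cut is precise, and it restores $Q\le CDh^{-2}$. Volumes of balls can only increase in the cover, so (1)--(3) follow.

\begin{case}
The general case.
\end{case}
Any ball of radius $\varrho/2$ lies in a compact good suborbifold. Its double is a closed good orbifold, which we call a model. It can be given geometry bounded independently of $\varrho$, and we choose the parameters above for this bound. On $O$ we use maximal families of $\delta'/2$-necks of scale at most $h/2$, and the threshold $\frac32Dh^{-2}$ for deletion. These choices remain allowed after a small perturbation of the metric.

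We claim that the flow on $O$ is arbitrarily close, on arbitrarily large balls, to flows on models as in Case 1, if $\varrho$ is large. We use induction over the bounded number of steps, with decreasing radii. Closeness persists on a smaller ball during smooth flow, because the curvature is bounded. At a cut, copy the necks of $O$ to the model. The copied family is already sufficient on a smaller ball, so we can complete it using only necks outside that ball. In the model, the components of high curvature have bounded diameter. So the same holds in $O$, and the deletions can be matched on a still smaller ball. The curvature bound after the cut passes from the models to $O$. This proves the claim. Statements (1)--(3) and Lemma~\ref{necks}(3) are local, so they pass to $O$ with slightly worse constants.

\smallskip
It remains to prove (4). Let $\mu(g,\tau)$ be the infimum of
\[
\int\tau(4|\nabla\phi|^2+R\phi^2)-\phi^2\log\phi^2\ -\tfrac32\log(4\pi\tau)-3
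\]
over $\|\phi\|_2=1$. By Jensen's inequality, the Sobolev constant gives $\mu\ge-A_0$ at the start, for $\tau\le3$. The quantity $\mu(g(t),\tau_0-t)$ is nondecreasing under smooth flow, and a lower bound on $\mu(g,r^2)$ gives noncollapsing at scale $r$ \cite[Sections 3 and 4]{P1}. There are $O(h^{-2})$ cuts. So it suffices to show that a cut lowers $\min(\mu,0)$ by at most $h^{10}$ for $\tau\in[\sigma^2,3]$. We may assume inductively that the bound $-A_0-1$ holds before the cut.

Let $\phi$ be a minimizer after the cut, with $\mu\le0$. We may assume that it lives on a component containing a new cap. In this component, balls of radius $h$ have volume at least $ch^3$. At points with $Q\ge(N\sigma)^{-2}$ this holds because a neck or a cap lies within bounded rescaled distance. At the other points it follows from the gradient estimate and the inductive bound.

The Euler--Lagrange equation gives $4\tau\Delta\phi\ge(\tau R-2\log\phi-C)\phi$. The mean value inequality at the maximum gives $\phi\le h^{-2}$ for small $h$. Hence $8\Delta\phi\ge R\phi\ge cQ\phi$ on $\{Q\ge1/h\}$. Let $d$ be the distance from $\{Q\le1/h\}$ in the metric $Qg$. Put $f=e^{c'd}-1$ with $c'$ small and universal, and test the inequality against $f^2\phi$. We get $\int Qf^2\phi^2\le C\max Q\le Ch^{-2}$.

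By Lemma~\ref{necks}(3), we have $d\ge(2\delta_0)^{-1}\log(1/h)$ on $\{Q\ge ch^{-2}\}$. As $\delta_0$ is small, $\phi^2$ has mass at most $h^{20}$ on this set, which contains the new caps. Cut $\phi$ off there, using a function of $Qh^2$. We obtain a test function for the metric before the cut, and the functional changes by at most $Ch^{-2}h^{20}$.
\end{proof}

\section{Restoring bounded geometry}\label{S6}

The bounds on the geometry at time $1$ are worse than those at time $0$. In this section we recover universal bounds, in two stages.

\begin{lemma}\label{blow}
Consider flows from Lemma~\ref{flow} with $N_i\to\infty$, and points $x_i$ at times in $[1/2,1]$. Suppose $s_i\to0$ and $\vol B(x_i,r)\ge wr^3$ for all $r\le s_i$. After rescaling by $s_i^{-2}$, a subsequence converges smoothly to a complete orbifold $X$ of nonnegative curvature. Either $X$ is flat or its asymptotic volume ratio is zero.
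\end{lemma}
\begin{proof}
The first part of (B) gives $s_i\le\rho(x_i)$ for large $i$. The second part gives convergence, and pinching gives nonnegative curvature. If the asymptotic volume ratio is positive, (B) applies with a fixed $w$ at every radius $r$ in $X$. So $Q\le Kr^{-2}$ for all $r$.
\end{proof}

Put $v=1/k$. Let $s(x)$ be the largest $r\le1$ such that $\vol B(x,r')\ge vr'^3$ for all $r'\le r$.

\begin{lemma}\label{nucl}
There are universal $s_0$, $\Lambda_1$ and $N_1$ with the following property. If $O$ is admissible, $N\ge N_1$ and $\kappa$ is small, then operations (b) and spreading make the metric at time $1$ $\Lambda_1$-regular without increasing $\Psi$. Every point with $s\le s_0$ and $Rs^2\le c$ lies within distance $Cs$ of a replaced domain.
\end{lemma}
\begin{proof}
Consider the limits $X$ of Lemma~\ref{blow} with $s_i=s(x_i)\to0$. The unit ball has volume $v$, so $X$ is neither $\R^3$ nor $\R^3/\Z_k$. Hence its asymptotic volume ratio is zero. It follows that, for each $L$, the function $s$ varies by a bounded factor on $B(x,Ls(x))$ when $s(x)$ is small. If $X$ is not flat, then $R>0$ at the base point. This follows from the strong maximum principle if $s_i\ge\sigma_i$, and from the gradient estimate otherwise.

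Suppose that $X$ is flat. Its rotations have order $k>6$, and admissibility excludes Klein bottles and closed flat manifolds. So $X$ is $T^2\times\R$, or a quotient of $(\R^2/\Z_j)\times\R$ by a screw motion. In the first case, the boundary tori of a slab have $H=0$. In the second case, the torus at radius $r$ has $H=1/r$ and area $O(r)$, so it has a slope of length $O(\sqrt r)$. In both cases $X$ has a compact domain to whose boundary Lemma~\ref{fill} applies with $j=k$.

By compactness there are universal $s_0,c,C,N_1$ and finitely many such model domains with the following property. Every point with $s(x)\le s_0$ either has $R(x)\ge cs(x)^{-2}$, or lies within distance $Cs(x)$ of a close copy of a model at scale $s(x)$. Choose a maximal disjoint family of these copies, with their collars, and replace them. Every remaining point of the second kind is now within distance $Cs$ of a new solid torus of comparable scale. Spread curvature from the solid tori over these neighborhoods. Then $R+1\ge cs^{-2}$ wherever $s\le s_0$. So the metric is regular with respect to a smoothing of $\min(s,s_0)$.
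\end{proof}

\begin{lemma}\label{coarse}
For each $S$ there are $h_0$, $\Lambda_0$ and $N_2$ with the following property. Suppose that the initial metric has Sobolev constant at most $S$, and $N\ge N_2$. Then cutting the metric at time $1$ at scale $h_0$ gives $\Lambda_0$-bounded geometry.
\end{lemma}
\begin{proof}
It suffices to find $K$ and $L$, depending only on $S$, such that all points with $Q\ge K$ are $(\delta_0,L)$-enclosed. Cutting then bounds the curvature, Lemma~\ref{flow}(4) bounds the volume of balls, and (B) bounds the derivatives.

Take counterexamples $x_i$ with $N_i$, $K_i$, $L_i\to\infty$. Let $q(x)$ be the largest $r$ with $Q\le r^{-2}$ on $B(x,r)$. Then $q(x_i)\to0$, and $q(x_i)/\sigma_i\to\infty$ by Lemma~\ref{flow}(3). Let $\mathcal X$ be the set of all limits at scale $q$ of points with these two properties, at times tending to $1$. By Lemmas~\ref{flow}(4) and \ref{blow}, each $X\in\mathcal X$ is noncollapsed, nonnegatively curved and not flat. So its asymptotic volume ratio is zero. By (B) and the strong maximum principle, $R>0$ on $X$. The set $\mathcal X$ is closed under rescaled limits at moving base points.

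Suppose that $X$ is not compact, and let $y\to\infty$. Noncollapsing gives $q(y)/d(x,y)\to0$. So the limits at $y$ split as $\R\times\Sigma$. If $\Sigma$ were not compact, a second limit would be flat, which is impossible. By compactness of $\mathcal X$, the diameter of $\Sigma$ is at most $Cq$ at every point. Hence (B) extends the limit flow backwards for a time comparable to $(\operatorname{diam}\Sigma)^2$. The earlier slices have two ends and lie in $\mathcal X$ up to scale, so we can repeat.

Thus $\Sigma$ is the last slice of a noncollapsed ancient flow. It is good by Lemma~\ref{flow}(1), so it is round \cite[11.3]{P1}. Therefore the distant points of $X$, if there are any, are centers of $\delta_0$-necks. So $x_i$ is enclosed for large $i$, a contradiction.
\end{proof}

\section{Nearly hyperbolic regions}\label{S7}

Running the flow on the whole orbifold would cost its whole volume at each stage. In this section we confine the cost to the places where $\Psi$ drops. We rescale so that $\kappa=1$, and constants may now depend on the original $\kappa$. Lemma~\ref{flow} gives a normalized flow for a short time $\tau$. Lengths from Sections~\ref{S4}--\ref{S6}, such as $s_0$, are rescaled accordingly.

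A \emph{round} begins with Lemma~\ref{tear} and continues with Lemma~\ref{flow}. It is of \emph{type I} if it ends with Lemma~\ref{nucl}, and of \emph{type II} if it ends with Lemma~\ref{coarse}. We will use its result only near the following set.

Let $\eta>0$ be small. After applying Lemma~\ref{tear}, let $B$ be the unit neighborhood of the set where $|E|\ge\eta$. In type I we add to this set the points with $\vol B(x,s_0)\le vs_0^3/2$. Let $d$ be the distance from $B$, and let $\ell$ be a large constant. In type I we apply Lemma~\ref{nucl} only to points with $d\le\ell/2$.

Put $F=|\nabla^{20}E|^2+a|\nabla^{19}E|^2$, with $a$ a large absolute constant. At the end of a round, smoothing gives bounds on $F$ that do not depend on the initial derivatives. Let $\Lambda_*$ be much larger than these bounds. We assume that $F\le\Lambda_*$ at the start, outside a bounded neighborhood of $B$. We choose $\eta$ after $\Lambda_*$. By interpolation, all derivatives of $E$ of order at most $19$ are then small away from $B$.

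\begin{lemma}\label{slow}
By deformations and operations of cost at most $C\vol B$, we can reach a metric that agrees with the result of the round on $\{d\le2\ell\}$. On $\{d\ge2\ell\}$ it is nearly hyperbolic and nearly isometric to the old metric. It satisfies $F\le\Lambda_*$ everywhere, and $\Psi$ has dropped by at least $c\vol B$.
\end{lemma}
\begin{proof}
\emph{The inner flow.} This is the flow of the round. By stability at each of its steps, it stays close to the initial metric on $\{d\ge\ell\}$ if $\ell$ is large. In particular there are no surgeries there.

Near a point with $|E|\ge\eta$, formula \eqref{diss} gives a definite drop of $\Psi$ at early times. For points near a sphere cut in Lemma~\ref{tear}, we use instead a nearby point of the smoothed tube. Near a point of small volume in type I, either \eqref{diss} gives a definite drop, or the metric hardly changes. In the latter case Lemma~\ref{nucl} replaces a nearby domain, and Lemma~\ref{fill} gives the drop. The total drop in $\{d\le\ell\}$ is at least $c_3\vol B$, with $c_3$ independent of $\ell$.

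\emph{The outer flow.} Smooth the initial metric near $B$ and enlarge it conformally there, by a factor that decreases slowly to $1$ within $\{d\le\ell/4\}$. We can arrange that its curvature has an absolute bound. Let $f$ be a cutoff function equal to $1$ on $\{d\le\ell/4\}$ and $0$ on $\{d\ge\ell/2\}$. Starting from this metric, solve
\[
\partial_tg=-2\chi E,\qquad \chi=\theta(w/\lambda),\qquad(1-\Delta_g)w=f .
\]
Here $\theta$ is concave, $\theta(x)=x$ for small $x$, and $\theta(x)=1$ for $x\ge2$. By the Harnack inequality we can choose the constant $\lambda$ so that $\chi=1$ on $\{d\le4\ell\}$. Components that miss $B$ are left fixed. Since $\int w=\int f$, we have
\begin{equation}\label{L1}
\int\chi\le C\vol B .
\end{equation}

The function $w$ is smoother than $g$, so DeTurck's trick gives short time existence. Elliptic estimates bound $|\nabla^j\chi|/\chi$ for $j\le22$ in terms of a bound for $F$. By the Bianchi identity,
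\[
\partial_tE=\chi\Delta E+\nabla\chi*\nabla E+\nabla^2\chi*E+\chi(*E+E*E).
\]
So the usual maximum principle estimates for $E$ and its derivatives apply. The flow exists on $[0,\tau]$, and on $\{d\ge\ell\}$ the derivatives of $E$ of order at most $19$ stay small as long as $F$ is bounded.

A positive solution of $\Delta w=w$ on $\mathbb H^3$ has $|\nabla\log w|\le1+\sqrt2$, by its Poisson representation. By compactness, and since $x\theta'\le\theta$ and $\theta''\le0$, we get
\begin{equation}\label{chi}
|\nabla\chi|^2\le6\chi^2,\qquad\Delta\chi\le\chi .
\end{equation}

For $a$ large and $\eta$ small, the same estimates give $(\partial_t-\chi\Delta)F\le\chi(1-F)$ on $\{d\ge\ell\}$, as long as $F\le2\Lambda_*$ where $\chi$ is not constant. Compare $F$ with
\[
\Lambda_*+Ce^{Ct-10(d-\ell)}-ct\min(1,e^{-3(d-4\ell)}),
\]
with the distance and the minimum smoothed. The minimum is at most $C\chi$ by \eqref{chi}, so this is a supersolution. For large $\ell$ it closes the continuity argument, and shows that $F\le\Lambda_*$ on $\{d\ge2\ell\}$ at time $\tau$.

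Next we show that the outer flow does not increase $\Psi$. The first variation of scalar curvature gives
\[
\partial_tu=\operatorname{div}\big(\chi\nabla u+2u\nabla\chi-2E(\nabla\chi)\big)+2\chi|E|^2-4\chi u .
\]
Write $E=E_0+ug/3$. Up to boundary terms, $-d\Psi/dt$ equals
\[
\int e^{-u/4}\Big(\frac{\chi|E_0|^2}2+\frac{\chi u^2}6+\frac{\chi|\nabla u|^2}{16}-\frac{E_0(\nabla\chi,\nabla u)}8+\frac{u\langle\nabla u,\nabla\chi\rangle}{12}\Big).
\]
By \eqref{chi}, the fourth term is at most $\chi|\nabla u|^2/16+3\chi|E_0|^2/8$ in absolute value. Let $p(u)=\int_0^uye^{-y/4}dy$, so that $0\le p(u)\le u^2e^{-u/4}$ for small $u$. The last term integrates to $-\frac1{12}\int p(u)\Delta\chi$, which is at least $-\frac1{12}\int\chi u^2e^{-u/4}$. Hence the integral is nonnegative.

\emph{Gluing.} On $\{\ell\le d\le4\ell\}$ the inner and outer flows solve the same equation, with the same initial data and bounded curvature. Apply the energy estimate for their difference \cite{Ko} with an exponential weight. For every $N'$, they differ by at most $C_{N'}e^{-N'\ell}$ in $C^4$ near $d=2\ell$. The volume of this region is at most $e^{C\ell}\vol B$.

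Let $\zeta$ be a cutoff function that passes from $1$ to $0$ on $\{2\ell\le d\le2\ell+1\}$. Compute $\Psi$ with weight $\zeta$ for the inner flow and with weight $1-\zeta$ for the outer flow. The terms involving $\nabla\zeta$ cancel up to the small difference just estimated.

At time $\tau$, both metrics have been smoothed there by ordinary Ricci flow. Identify them by a smoothing of the identity map, and interpolate. The result has $F\le\Lambda_*$. For large $N'$ and $\ell$, the total error in $\Psi$ is less than $\frac12c_3\vol B$. The inner region has volume at most $C\vol B$ and undergoes boundedly many steps. So the bound on the cost follows from \eqref{L1}.
\end{proof}

\begin{lemma}\label{refill}
Let $k$ be large. Suppose $O$ is admissible and nonempty, and the set $B$ for type I is empty. Then an operation (e) lowers $\Psi$ by at least $c$ times the length of its curve. The new solid torus has universally bounded geometry in the original units.
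\end{lemma}
\begin{proof}
Fix a large radius $r_1$. By J\o rgensen's inequality, the axes of rotations of order $k$ in a Kleinian group are far apart when $k$ is large. By compactness, for small $\eta$ the marked curves have disjoint embedded tubes of radius $r_1+1$. In these tubes the metric is close to $dr^2+\sinh^2r\,d\vartheta^2+\cosh^2r\,dz^2$.

Let $N\subset Y$ be a component of the exterior. Each boundary torus cuts off a piece of $Y$. Suppose that, in every piece with compressible boundary, the compressing slope has length more than $10$ at radius $r_1$. Interpolate the metric to exact cusps near radius $r_1$, keeping the curvature negative. By the $2\pi$ theorem \cite{BlH}, filling these slopes gives a complete negatively curved manifold of finite volume. Its remaining boundary tori are incompressible on both sides. So a summand of $Y$ has a hyperbolic piece, which contradicts $Y\in\Y$.

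Hence some compressing slope has length at most $10$. If $r_1$ is large enough, we can move inwards by a fixed distance to a torus on which its length $\lambda$ is small. At scale $\lambda$ the metric is close to a flat product. Lemma~\ref{fill} applies with $j=1$ and $H=0$, and gives the drop of $\Psi$. The old curve has length at least $cs_0$, since $B$ is empty. So both $\lambda$ and the length of the new core are at least $cs_0$, with $c$ universal.
\end{proof}

\section{The count}\label{S8}

We now prove Theorem~\ref{T2}. Let $\mathcal T$ be a triangulation of $M\in\Y$ with $n$ tetrahedra.

\begin{step}\label{st1}
Construct a metric of bounded geometry and volume $O(n)$.
\end{step}

The complement of a neighborhood of the vertices has a handle structure dual to $\mathcal T$. Give the 0-handles and 1-handles standard shapes. Make each 2-handle a thickened strip whose length is proportional to the valence of its edge. This gives bounded geometry, volume $O(n)$, and a product collar on each boundary sphere $(\Sigma,\gamma)$.

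Uniformize $\Sigma$ so that its area measure has center of mass zero, and write the round metric as $b^2\gamma$. The image of a small $\gamma$-disk omits a connected set of definite diameter. So Koebe's theorem and elliptic estimates bound $b$ and the derivatives of $\log b$. In the Poincar\'e ball, take the region whose Euclidean distance from the boundary in each direction is at least $cb$. Its boundary metric is uniformly comparable to $\gamma$, with bounded derivatives. Its hyperbolic volume is at most its boundary area. Glue it in along a collar.

The subdivided dual graph of $\mathcal T$ maps to a net in this metric with bounded fibers and bounded edge lengths. By Lemma~\ref{lip}, it is obtained from the net by $O(n)$ local moves. This graph and $O(n)$ further bits determine $\mathcal T$.

\begin{step}
Choose the constants.
\end{step}

First choose $k$. Lemma~\ref{nucl} gives $\Lambda_1$. Enlarge it so that it also covers nearly hyperbolic regions that are noncollapsed at scale $s_0$. Lemma~\ref{tear}(4) then gives a Sobolev constant $S$, and Lemma~\ref{coarse} gives $\Lambda_0$. Enlarge $\Lambda_0$ so that it also covers those regions, the solid tori of Lemma~\ref{refill}, and the metric of Step~\ref{st1}. All these constants are universal.

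A round of type I starts with $\Lambda_0$-bounded geometry. Lemma~\ref{tear}(3) gives a bound independent of $\varrho$, so Lemma~\ref{flow} determines $\varrho$. The round ends with a $\Lambda_1$-regular metric whose geometry is bounded in terms of $\Lambda_0$. This bound determines the parameters for type II in the same way. A round of type II then ends with $\Lambda_0$-bounded geometry again.

Now choose $\kappa$ small enough for both types, and then $\Lambda_*$, $\eta$ and $\ell$, in this order. Scale up the metric of Step~\ref{st1} by a constant, so that $R\ge-7\kappa$ and $F\le\Lambda_*$. Then $\Psi=O(n)$.

\begin{step}
Reduce $M$ to the empty set.
\end{step}

Alternate rounds of types I and II, each performed as in Lemma~\ref{slow}. If $B$ is empty in a round of type I and the orbifold is not empty, apply Lemma~\ref{refill} and start that round again. The orbifold stays admissible by Lemma~\ref{top}. Regions left to the outer flow stay noncollapsed at scale $s_0$, because they enter $B$ in type I as soon as their volume is too small.

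The curves unmarked by Lemma~\ref{tear} lie in $B$ for the round that follows. So every stage costs at most a constant times the drop of $\Psi$. Each round of type I with $B\ne\emptyset$, and each use of Lemma~\ref{refill}, lowers $\Psi$ by a definite amount. Since $\Psi\ge0$, the process ends, and it can end only with the empty set. We have found a reduction of cost $O(n)$.

\begin{step}
Encode the triangulation.
\end{step}

By Lemma~\ref{net} and Step~\ref{st1}, the subdivided dual graph of $\mathcal T$ is obtained from a planar graph with $O(n)$ vertices by $O(n)$ local moves. By Lemma~\ref{count}, there are at most $C^n$ such graphs, and each comes from at most $C^n$ triangulations. This proves Theorem~\ref{T2}, and hence Theorem~\ref{T1}. \qed

\begin{remark}
\begin{enumerate}
\item Several constants come from compactness arguments, so the proof gives no value for $C$.
\item The hypothesis on homology makes the cuts separate and the surfaces planar. The hypothesis on simplicial volume is used only in Lemma~\ref{refill}. We have not treated manifolds outside $\Y$.
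\end{enumerate}
\end{remark}

\end{document}
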